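\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,hyperref}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\Qb{\overline{\mathbb{Q}}}
\def\db{\bar\partial}

\begin{document}

\title{Global nilpotence and rigidity of accessory parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a globally nilpotent Fuchsian operator of any order $r\ge 2$ with small local exponents cannot move in a family: the underlying pointed curve and the normalized operator are defined over $\Qb$. This gives the Grothendieck--Katz and Bombieri--Dwork conjectures for such operators, in particular for all opers on curves of genus at least two, as soon as one modulus is transcendental.
\end{abstract}

\tableofcontents

\section{Introduction}

The Heun operator
\begin{equation}\label{heun}
D=\frac{d}{dx}x(x-1)(x-t)\frac{d}{dx}+x+a
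\end{equation}
has regular singular points $0,1,t,\infty$. At each of them the two exponents are equal, whatever the value of the accessory parameter $a$. For special pairs $(t,a)$, such as $(-1,0)$, it is a Picard--Fuchs operator, and then its $p$-curvature is nilpotent for almost all primes $p$ \cite{K1}. Operators with this property are called \emph{globally nilpotent}. To determine them among operators with given exponents is Dwork's accessory parameter problem, see \cite{D,Beu,BM}.

Let us look for a one-parameter family of solutions, with $a\in\Qb(t)$. A finite pole of $a(t)$ would give the $p$-curvature a non-nilpotent leading term, and so would a multiple pole at $t=\infty$. Hence $a=a_0+a_1t$. At $t=0,1,\infty$ two singular points merge.\footnote{For $t=\infty$ one divides $D$ by $t$ before passing to the limit.} The differences of exponents at the merged point are given by
$$\nu_0^2=1+4a_0,\qquad \nu_1^2=-3-4a_0-4a_1,\qquad \nu_\infty^2=1+4a_1,$$
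so that
\begin{equation}\label{minus}
\nu_0^2+\nu_1^2+\nu_\infty^2=-1.
\end{equation}
But the three limit operators are again globally nilpotent, which forces $\nu_0,\nu_1,\nu_\infty$ to be rational. So there is no such family. The negative sign in (\ref{minus}) is a general phenomenon, and its simplest consequence is the following.

{\bf Claim.} Let $P\in\C[x]$ be monic of degree $m\ge 3$ with simple roots, and let $Q=\frac{(m-1)^2}{4}x^{m-2}+\dots\in\C[x]$. If $\frac{d}{dx}P\frac{d}{dx}+Q$ is globally nilpotent, then after an affine change of $x$ and a rescaling of the operator all coefficients of $P$ and $Q$ are algebraic.

We treat Fuchsian operators $D$ of any order $r\ge2$ on a smooth projective complex curve $C$ of any genus $g$. Let $x_1,\dots,x_n$ be the singular points, apparent ones included, with $2g-2+n>0$. The exponents are always assumed to be rational, which is necessary for global nilpotence \cite{K1}. For a point with exponents $e_1,\dots,e_r$ define $\theta\ge0$ by
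\begin{equation}\label{theta}
\theta^2=\frac{12}{r^2(r^2-1)}\sum_{j<k}(e_j-e_k)^2 .
\end{equation}
Thus $\theta=|e_1-e_2|$ for $r=2$, and $\theta=1$ at a nonsingular point. We call the exponents \emph{small} if the values $\theta_i$ at the points $x_i$ satisfy one of two conditions:
\begin{itemize}
\item $g\ge1$, all $\theta_i<1$, and $\theta_i^2+\theta_j^2<1$ for $i\ne j$;
\item $g=0$, $n\ge4$, and $\theta_i^2\le\frac{n-3}{2n-4}$ for all $i$, with at least one strict inequality.
\end{itemize}
This covers all operators without singular points (opers) in genus $g\ge2$. It also covers the exponents $\theta_i\in\{0,\frac12,\frac13,\dots\}$ of every hyperbolic orbifold that has moduli.

Our main result is that \emph{if $D$ is globally nilpotent and has small exponents, then $(C,x_1,\dots,x_n)$ and the normal form of $D$ are defined over $\Qb$}. For second order operators with zero $p$-curvature we get the same conclusion in the whole range $\theta_i<1$, $\sum(1-\theta_i)>2-2g$.

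The Grothendieck--Katz conjecture \cite{K2} says that an operator with zero $p$-curvature for almost all $p$ has algebraic solutions. The Bombieri--Dwork conjecture \cite{An} says that a globally nilpotent operator comes from geometry. For operators with small exponents which are not defined over $\Qb$ we prove both, by showing that their hypotheses never hold.

The closest earlier results concern connections with zero $p$-curvature on the \emph{generic} curve, where all $3g-3+n$ moduli are algebraically independent. Shankar \cite{S} proved that simple loops then have finite monodromy. Patel, Shankar and Whang \cite{PSW} proved the Grothendieck--Katz conjecture there in rank two. They also showed that in any smooth projective family with zero $p$-curvature the monodromy is constant, conditionally on a semisimplicity conjecture. Our connections are more special than theirs. In exchange, the order is arbitrary, nilpotence is enough, one transcendental modulus is enough, and no conjecture is assumed. We prove neither conjecture for operators defined over $\Qb$; see \cite{EG} for recent progress of a different kind.

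Section 2 contains lemmas on degenerations of nilpotent operators. In Section 3 we generalize (\ref{minus}) to any family of curves, the result is formula (\ref{fuchs}). In Section 4 we combine it with a positivity statement and prove the main Theorem 3. Section 5 deals with zero $p$-curvature. In Section 6 we prove the Claim and show that some restriction on the exponents is necessary.

\section{Lemmas on nilpotent operators}

Let $C$ be a smooth projective curve over a field $K$ of characteristic zero. Let $z$ be a non-constant rational function on $C$, let $\partial=d/dz$, and
$$D=\partial^r+a_1\partial^{r-1}+\dots+a_r,\qquad a_i\in K(C).$$
A \emph{model} of $D$ is a finitely generated subring $A\subset K(C)$ which contains the $a_i$ and is stable under $\partial$. Denote by $N(D)$ the set of primes $p$ such that $D$ is a right divisor of some power of $\partial$ in $(A/pA)[\partial]$. Denote by $N_0(D)$ the set of $p$ such that $D$ is a right divisor of $\partial^p$.

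For two models $A\subset A'$ the map $A/pA\to A'/pA'$ is injective for almost all $p$. So both sets are defined up to finitely many primes, and inclusions between them are understood in this sense. For large $p$ the ring $A/pA$ is reduced and $\partial^p$ is central. Its action on the module $M=(A/pA)[\partial]/(A/pA)[\partial]D$ is the $p$-curvature. Thus $N(D)$ and $N_0(D)$ are the sets of primes where the $p$-curvature is nilpotent and zero, respectively. A ring homomorphism commuting with $\partial$ can only enlarge these sets.

Substituting $\partial-a_1/r$ for $\partial$ in $D$, we get an operator with $a_1=0$, the \emph{normal form} of $D$ in the coordinate $z$. To get the normal form in another coordinate, one first rewrites $D$ in that coordinate and divides by the leading coefficient. A point is \emph{singular} if the normal form in a local coordinate has a pole there. The operator is \emph{Fuchsian} if each $a_i$ of such a normal form has a pole of order at most $i$.

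Put $u^z=6a_2/(r^3-r)$, where $a_2$ is taken from the normal form in $z$. It is classical (see \cite{DIZ}) that $u$ is a projective connection:
\begin{equation}\label{proj}
u^z=u^{\tilde z}\Big(\frac{d\tilde z}{dz}\Big)^2+\frac12\{\tilde z;z\},
\end{equation}
where $\{\tilde z;z\}$ is the Schwarzian derivative. At a Fuchsian point $z=0$, comparing the coefficients of degree $r-2$ in the indicial polynomial gives
\begin{equation}\label{lead}
u^z=\frac{1-\theta^2}{4z^2}+O(z^{-1}),
\end{equation}
with $\theta$ as in (\ref{theta}).

{\bf Lemma 1.} The sets $N(D),N_0(D)$ do not depend on $z$, and they can only grow when $D$ is replaced by its normal form.

{\bf Proof.} The $p$-curvature is $p$-linear in the vector field \cite{K1}, which gives the first statement. Passing to the normal form tensors $M$ with a rank one module whose $r$-th power is dual to $\det M$. The $p$-curvature of $\det M$ is the trace of that of $M$, so it vanishes for large $p\in N(D)$. Hence for such $p$ the rank one module has zero $p$-curvature, and tensoring with it does not change the $p$-curvature of $M$. $\square$

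By a \emph{family} we mean a morphism $f:Y\to B$ from a smooth projective surface to a smooth projective curve, whose fibers are connected and reduced with at most nodes, together with $n\ge0$ disjoint sections $x_1,\dots,x_n$.

{\bf Lemma 2.}\footnote{This is the Newton polygon argument of \cite{K1}. For zero $p$-curvature it is used in this way in \cite{PSW}. Compare also the finiteness theorems for nilpotent operators in \cite{D,M1}.} Let $Y\to B$ be a family over $\Qb$, and $\Gamma$ a component of a fiber. Let $z$ be a rational function on $Y$ which restricts to a non-constant function on $\Gamma$. Let $D=\partial^r+\sum a_i\partial^{r-i}$ be an operator on the generic fiber with $N(D)$ infinite. Then the $a_i$ have no pole along $\Gamma$, and the restricted operator $D_\Gamma$ satisfies $N(D_\Gamma)\supset N(D)$ and $N_0(D_\Gamma)\supset N_0(D)$.

{\bf Proof.} Let $t$ be a local coordinate on $B$ at $f(\Gamma)$. At the generic point of $\Gamma$ the function $t$ is a uniformizer and $dz$ generates the relative differentials. Spreading out a small affine neighborhood of this point, we find a finitely generated ring $A\ni t$, stable under $\partial$, such that $A/tA\subset\Qb(\Gamma)$ and $a_i\in A[1/t]$. Since $A/tA$ has no $\Z$-torsion, $t$ is not a zero divisor in $A/pA$.

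Suppose that some $a_i$ has a pole. Let $A'=A[\tau]$, where $\tau^{r!}=t$ and $\partial\tau=0$, and put
$$k=r!\max_i\big(-\mathrm{ord}_\Gamma(a_i)/i\big)\in\Z_{>0},\qquad \delta=\tau^k\partial,\qquad c_i=\tau^{ik}a_i.$$
All $c_i$ lie in $A'$, and some $c_j$ is nonzero in $A'/\tau A'=A/tA$. We have
$$\tau^{rk}D=\delta^r+c_1\delta^{r-1}+\dots+c_r.$$
Let $p\in N(D)$ be large. Divide a high power $\delta^l$ by this operator in $A'[\delta]$. The remainder vanishes modulo $p$ after inverting $\tau$, hence it vanishes modulo $p$. Modulo $\tau$ the ring $A'[\delta]$ is commutative. So $X^r+c_1X^{r-1}+\dots+c_r$ divides $X^l$ over $A/(p,t)$. But for almost all $p$ there is a homomorphism from $A/tA$ to a field of characteristic $p$ which does not kill $c_j$. This is a contradiction.

Thus $a_i\in A$. If $D$ divides $\partial^l$ over $A[1/t]/(p)$, then it does so over $A/pA$, and we can reduce modulo $t$. $\square$

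{\bf Lemma 3.}\footnote{For density one this is a theorem of Katz \cite{K1}. The argument is his.} Let $D$ be an operator on a curve $C$ over $\Qb$. If $N(D)$ has upper density greater than $1/2$, then $D$ is Fuchsian with rational exponents.

{\bf Proof.} Let $z$ be a local coordinate at $x\in C$. Apply Lemma 2 to the blow-up of $C\times\P^1$ at $(x,0)$, its exceptional curve $\Gamma$, and the function $s=z/t$. In the coordinate $s$ the coefficients of $D$ are $t^ia_i$, of order $i+\mathrm{ord}_xa_i$ along $\Gamma$. So $D$ is Fuchsian at $x$, and $D_\Gamma=s^{-r}I(s\partial_s)$, where $I$ is the indicial polynomial.

Modulo $p$ we have $s^{pl}\partial_s^{pl}=((s\partial_s)^p-s\partial_s)^l$. Hence for large $p\in N(D)$ the polynomial $I(X)$ divides a power of $X^p-X$ modulo every prime above $p$. If $e$ is a root of $I$, then almost all $p\in N(D)$ split completely in $\Q(e)$. By Chebotarev's theorem $\Q(e)=\Q$. $\square$

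\section{A Fuchs relation for families}

Let $f:Y\to B$ be a family over $\C$. Denote by $\omega$ the relative dualizing sheaf, and put $\psi_i=\omega\cdot x_i=-x_i^2$. Let $Y^\circ$ be the complement of the nodes and the sections. On $Y^\circ$ we use holomorphic coordinates $(z,t)$, where $t$ comes from $B$.

A \emph{relative projective connection with exponents $\theta_i$} is a collection of holomorphic functions $u^z$, one for each such chart, with two properties. They satisfy (\ref{proj}), with derivatives taken at fixed $t$. Along $x_i=\{z=0\}$ they satisfy (\ref{lead}) with a constant $\theta=\theta_i$.

For $\zeta=\log z$ formula (\ref{proj}) gives $u^\zeta=z^2u^z-\frac14$. So $u^\zeta$ extends to $x_i$ with the value $-\theta_i^2/4$.

Near a node $e$ choose coordinates with $t=zw$. The coordinates $\log z$ and $\log w=\log t-\log z$ on a fiber differ by an affine map. Hence $u^{\log z}$ and $u^{\log w}$ glue to a holomorphic function on a punctured neighborhood of $e$. It extends to $e$ by Hartogs' theorem, and we write its value there as $-\nu_e^2/4$. In other words, the restriction of $u$ to either branch at $e$ satisfies (\ref{lead}) with $\theta^2=\nu_e^2$.

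{\bf Theorem 1.} For any relative projective connection we have
\begin{equation}\label{fuchs}
\omega^2+\sum_{i=1}^n(1-\theta_i^2)\psi_i+\sum_e\nu_e^2=0,
\end{equation}
where $e$ runs over the nodes of all fibers.

{\bf Proof.} In this proof $\partial,\db$ are the Dolbeault operators on $Y$, and subscripts denote partial derivatives. We will write down a primitive of $c_1(L)^2$ on $Y^\circ$, where $L=\omega(\sum x_i)$ and $L^2=\omega^2+\sum\psi_i$.

Choose a smooth Hermitian metric on $L$ in which $dz/z$ has norm $1$ near each node. In a chart write $|dz|^2=e^{-\varphi}$, so that $c_1(L)=\frac{i}{2\pi}\partial\db\varphi$. By a partition of unity choose also a smooth lift $\partial_t+v\partial_z$ of the vector field $\partial_t$ to $Y^\circ$, with the following behavior in the coordinate $\zeta=\log z$:
\begin{itemize}
\item near a section, $v$ extends smoothly to $z=0$;
\item near a node, $v=\rho/t$, where $\rho=|w|^2/(|z|^2+|w|^2)$.
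\end{itemize}
The last expression is smooth for $z\neq0$. In the coordinate $\log w$ it becomes $(1-\rho)/t$, which is smooth for $w\ne0$. Put
$$\sigma=\varphi_t+v\varphi_z+v_z,\qquad q=2u-\varphi_{zz}+\tfrac12\varphi_z^2,\qquad \alpha=\db\varphi_z,\qquad \mu=\db v.$$
Under a change $\tilde z=\tilde z(z,t)$ we have $\varphi=\tilde\varphi+\log|\tilde z_z|^2$ and $\tilde v=\tilde z_t+\tilde z_zv$. Together with (\ref{proj}) this gives
$$\sigma=\tilde\sigma,\qquad q=\tilde z_z^2\,\tilde q,\qquad \alpha=\tilde z_z\,\tilde\alpha,\qquad \tilde\mu=\tilde z_z\,\mu.$$
Under a change of $t$ both $\sigma\,dt$ and $dt\wedge\mu$ are invariant. Hence
$$\eta=dz\wedge dt\wedge(\sigma\alpha+q\mu)+dt\wedge\alpha\wedge\mu$$
is a globally defined $3$-form on $Y^\circ$. Since $u$ is holomorphic,
$$\db\sigma=\db\varphi_t+\varphi_z\mu+v\alpha+\mu_z,\qquad \db q=-\alpha_z+\varphi_z\alpha.$$
Therefore
\begin{align*}
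d\eta&=dz\wedge dt\wedge\big(\db\sigma\wedge\alpha+\db q\wedge\mu+(\alpha\wedge\mu)_z\big)\\
&=dz\wedge dt\wedge\db\varphi_t\wedge\db\varphi_z=\tfrac12(\partial\db\varphi)^2=-2\pi^2c_1(L)^2.
\end{align*}
By Stokes' formula, $2\pi^2L^2$ is the limit as $\varepsilon\to0$ of the integrals of $\eta$ over the boundaries of the $\varepsilon$-neighborhoods of the nodes and the sections. We compute these in the coordinate $\zeta$.

Near a node $\varphi=0$, so that
$$\eta=2u^\zeta\,\frac{dz}{z}\wedge\frac{dw}{w}\wedge d\rho.$$
On the sphere $|z|^2+|w|^2=\varepsilon^2$ the form $\frac{dz}{z}\wedge\frac{dw}{w}\wedge d\rho$ equals $-d\arg z\wedge d\arg w\wedge d\rho$. It is positive for the boundary orientation and has integral $4\pi^2$. So the node contributes $-2\pi^2\nu_e^2$.

Near $x_i$ the functions $\varphi,v,\sigma$ are smooth up to $z=0$. Since $\partial_\zeta=z\partial_z$, we have $\alpha=O(|z|)$ and $q=-\theta_i^2/2+O(|z|)$. Only the term $q\,d\zeta\wedge dt\wedge\mu$ survives in the limit, and it gives
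$$-\frac{\theta_i^2}{2}\cdot2\pi i\int_{x_i}dt\wedge\db v.$$
If $z$ is multiplied by a unit $h$, then the restriction of $v\,dt$ to $x_i$ increases by $d\log h$. So $-v\,dt$ is a connection form on the normal bundle of $x_i$. This bundle has degree $-\psi_i$, hence the last integral equals $2\pi i\psi_i$. The section contributes $2\pi^2\theta_i^2\psi_i$.

We obtain $L^2=\sum\theta_i^2\psi_i-\sum\nu_e^2$, which is (\ref{fuchs}). $\square$

For the operator (\ref{heun}), $Y$ is $\P^1\times\P^1$ blown up at three points. Here $\omega^2=-3$, $\psi_i=1$ and $\theta_i=0$, so (\ref{fuchs}) becomes (\ref{minus}).

{\bf Remark 1.} Relations of this type are known. For a family without nodes and sections, (\ref{fuchs}) is the obstruction to relative projective structures found by Zhao (see \cite{Se}). Deroin and Guillot \cite{DG} prove index formulas for projective structures along foliations with isolated singularities. The comparison of $u$ with $\varphi_{zz}-\frac12\varphi_z^2$ is familiar from Zograf and Takhtajan \cite{ZT}. The new point below is that global nilpotence fixes the sign of the last term of (\ref{fuchs}).

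\section{Positivity and algebraicity}

{\bf Theorem 2.} Let $Y\to B$ be a family over $\Qb$. Let $D$ be a Fuchsian operator on its generic fiber with arbitrary rational exponents, nonsingular outside $x_1,\dots,x_n$. If $N(D)$ has upper density greater than $1/2$, then $D$ defines a relative projective connection, all $\nu_e$ are real, and
\begin{equation}\label{ineq}
\omega^2+\sum_{i=1}^n(1-\theta_i^2)\psi_i\le0.
\end{equation}

{\bf Proof.} Let $z$ be a rational function on $Y$ which is a relative coordinate near a smooth point of a fiber. If the point lies on $x_i$, we choose $z$ to vanish on $x_i$. By Lemmas 1 and 2 the rational function $u^z$ has no pole along the fiber component through this point. Its only possible horizontal pole there is along $x_i$, where (\ref{lead}) holds. As $Y$ is smooth, $u^z$ (respectively $z^2u^z$) is regular near the point. So $u$ is a relative projective connection with exponents $\theta_i$.

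Let $\Gamma$ be a fiber component through a node $e$. The restriction of $u$ to $\Gamma$ is the projective connection of the operator $D_\Gamma$ obtained from the normal form of $D$. By Lemmas 2 and 3 this operator is Fuchsian with rational exponents on the normalization of $\Gamma$. By (\ref{lead}) the number $\nu_e^2$ is given by (\ref{theta}) at a point above $e$. So $\nu_e^2\ge0$, and (\ref{ineq}) follows from Theorem 1. $\square$

{\bf Lemma 4.} Let $Y\to B$ be the minimal resolution of a non-isotrivial family of stable $n$-pointed curves with smooth generic fiber. If the $\theta_i$ are small, then the left hand side of (\ref{ineq}) is positive.

{\bf Proof.} Put $h_i=1-\theta_i^2$ and $\Delta=\omega^2+\sum h_i\psi_i$. Under a finite base change of the stable family, $\Delta$ is multiplied by the degree.

Let $g\ge1$. Then $h_i>0$, and $h_i+h_j>1$ for $i\ne j$. Contract $(-1)$-curves in the fibers one at a time to get the relatively minimal model $Y_0$, with dualizing sheaf $\omega_0$. Let $I_k$ be the set of sections meeting the $k$-th contracted curve. The preimage of this curve in $Y$ contains a $(-1)$-curve, which meets at least two sections by stability. So $|I_k|\ge2$. The $k$-th contraction increases $\omega^2$ by $1$ and decreases $\omega\cdot x_i$ by $1$ for $i\in I_k$. Hence
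\begin{equation}\label{sum}
\Delta=\omega_0^2+\sum_ih_i\,(\omega_0\cdot x_i)+\sum_k\Big(\sum_{i\in I_k}h_i-1\Big).
\end{equation}
For $g\ge2$, by Arakelov's theorem \cite{Ar}, $\omega_0$ is nef, and $\omega_0^2>0$ unless $Y_0$ is isotrivial. For $g=1$ the sheaf $\omega_0$ is the pullback of a line bundle on $B$ of non-negative degree, and this degree is positive unless $Y_0$ is isotrivial. So all terms in (\ref{sum}) are non-negative, and $\Delta>0$ if $Y_0$ is not isotrivial.

Otherwise we may assume that $Y_0=C\times B$. If $g\ge2$, then some $x_i:B\to C$ is non-constant, and $\omega_0\cdot x_i>0$. If $g=1$, then some $x_i-x_j:B\to C$ is non-constant. So $x_i$ and $x_j$ meet in $Y_0$, and the last sum in (\ref{sum}) is not empty.

Let $g=0$. For distinct $i,j,k$ we can contract $Y$ to $\P^1\times B$ so that $x_i,x_j,x_k$ become $0,1,\infty$. This shows that $-\omega^2$ is the number of nodes. It also shows that $\psi_i$ is the number of nodes separating $x_i$ from both $x_j$ and $x_k$. Average over the pairs $\{j,k\}$. A node which separates $m$ sections from the other $n-m$ contributes to $\psi_i$ the positive number
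$$\binom{n-m}{2}\Big/\binom{n-1}{2}\qquad\text{or}\qquad\binom{m}{2}\Big/\binom{n-1}{2},$$
according to the side of $x_i$. Since $2\le m\le n-2$, the sum of these numbers over $i$ is
$$\frac{m(n-m)}{n-1}\ge\frac{2n-4}{n-1}.$$
Smallness means that $h_i\ge\frac{n-1}{2n-4}$, with at least one strict inequality. So every node makes a positive contribution to $\Delta$. There is at least one node because $M_{0,n}$ is affine. $\square$

{\bf Theorem 3.} Let $D$ be a Fuchsian operator of order $r\ge2$ with rational exponents on a smooth projective complex curve $C$, nonsingular outside $x_1,\dots,x_n$, where $2g-2+n>0$. Suppose that $N(D)$ has upper density greater than $1/2$.

{\bf 1.} If the exponents are small, then $(C,x_1,\dots,x_n)$ is defined over $\Qb$.

{\bf 2.} If $(C,x_1,\dots,x_n)$ is defined over $\Qb$, then so is the normal form of $D$ in any coordinate $z\in\Qb(C)$.

{\bf Proof.} Replace $D$ by its normal form. All data are defined over the function field of an irreducible variety $S$ over $\Qb$. After shrinking $S$ they spread out to a smooth family of pointed curves with operators. We may assume that these operators have the same exponents and no other singular points, and that the generators of a model of $D$ are regular on a dense open subset of each fiber. Restriction to a curve $B^\circ\subset S$ is then a homomorphism of models commuting with $\partial$. So it can only enlarge $N(D)$ and $N_0(D)$.

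If the pointed curve is not defined over $\Qb$, then the map $S\to M_{g,n}$ is non-constant. Choose $B^\circ$ on which it is non-constant. After a finite base change, stable reduction gives a family $Y\to B$ over $\Qb$ as in Lemma 4. That lemma contradicts Theorem 2, which proves the first part.

In the second part the poles of the coefficients of $D$ lie among the $x_i$ and the zeros and poles of $dz$. These are $\Qb$-points. So $a_i=\sum_jc_{ij}g_j$, where $c_{ij}\in\C$ and the $g_j\in\Qb(C)$ are linearly independent over $\Qb$. Suppose that some $c_{ij}$ is transcendental. Choose $B^\circ$ on which it is non-constant. It has a pole at a point $b$ of the smooth completion $B$. Then $a_i$ has a pole along $C\times\{b\}\subset C\times B$, contrary to Lemma 2. $\square$

{\bf Corollary 1.} Let $D$ have small exponents, and suppose that the pointed curve or the normal form of $D$ is not defined over $\Qb$. Then the $p$-curvature of $D$ is not nilpotent for a set of primes of lower density at least $1/2$. In particular, the Grothendieck--Katz and Bombieri--Dwork conjectures hold for $D$.

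{\bf Corollary 2.} A smooth projective complex curve is defined over $\Qb$ if and only if it carries a globally nilpotent second order operator, with $2g-2+n>0$, whose two exponents are equal at every singular point.

{\bf Proof.} If the curve is defined over $\Qb$, pull back the Legendre operator along a Belyi map \cite{Bel}. The converse is trivial for $g=0$ and follows from Theorem 3 for $g\ge1$. $\square$

\section{Second order operators with zero $p$-curvature}

So far we have used only the inequality $\nu_e^2\ge0$. When the $p$-curvature vanishes one can do better. Denote by $\langle\theta\rangle$ the distance from $\theta$ to the nearest odd integer.

{\bf Lemma 5.}\footnote{Inequalities of this type for bundles with zero $p$-curvature go back to Mochizuki \cite{M2}.} Let $D=\partial^2+u$ be a Fuchsian operator on $\P^1$ over $\Qb$ with rational exponents, nonsingular outside $y_0,\dots,y_m$. Let $\theta_j$ be the difference of exponents at $y_j$. If $N_0(D)$ contains almost all primes, then
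$$\langle\theta_0\rangle\le\langle\theta_1\rangle+\dots+\langle\theta_m\rangle.$$

{\bf Proof.} Choose the coordinate $x$ so that all $y_j$ are finite, and put $b_j=\langle\theta_j\rangle$. The exponents $(1\pm\theta_j)/2$ can be written as $n_j+b_j/2$ and $1-n_j-b_j/2$, with $n_j\in\Z$. Take a large $p\in N_0(D)$ such that all $(p-1)b_j/2$ are integers. Modulo $p$ the exponents are
$$m_j^-=n_j-(p-1)b_j/2,\qquad m_j^+=1-m_j^-.$$

Reduce $D$ to $k=\overline{\mathbb F}_p$. By Cartier's theorem its rational solutions form a two-dimensional space $V$ over $k(x^p)$. At any point of $\P^1$, eliminating leading terms gives a basis of $V$ whose two orders are distinct modulo $p$. These orders represent the two exponents. Multiplying by elements of $k(x^p)$, we make them equal to $m_j^\pm$ at $y_j$, to $0,1$ at the other finite points, and to $-1,0$ at $\infty$.

These local bases define a rank two vector bundle $\mathcal V$ on the line with coordinate $x^p$. The Wronskian of each basis lies in $k(x^p)$ and has order zero at the corresponding point. So $\det\mathcal V$ is trivial and $h^0(\mathcal V)\ge2$. Hence there is a nonzero section $y$ whose coefficient at the basis vector of order $m_0^-$ vanishes at $y_0$. As a rational function of $x$ it satisfies
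\begin{gather*}
\mathrm{ord}_{y_0}y\ge\min(m_0^+,\,m_0^-+p)=pb_0/2+O(1),\\
\mathrm{ord}_{y_j}y\ge-pb_j/2+O(1),\qquad j\ge1.
\end{gather*}
Its only other possible pole is a simple one at $\infty$. The sum of all orders of $y$ is zero. Divide by $p$ and let $p\to\infty$. $\square$

We also need the following case of the ampleness of the CM line bundle on moduli of stable pairs \cite{PX}. Let $0<\beta_i\le1$ be rational weights. For a non-isotrivial family of weighted stable curves in the sense of Hassett \cite{H} over a complete curve, one has
\begin{equation}\label{cm}
\Big(\omega+\sum\beta_ix_i\Big)^2>0.
\end{equation}

{\bf Theorem 4.} Let $D$ be a second order Fuchsian operator on a smooth projective complex curve $C$, nonsingular outside $x_1,\dots,x_n$. Suppose that the differences of exponents are rational and satisfy
$$0\le\theta_i<1,\qquad \sum(1-\theta_i)>2-2g.$$
If the $p$-curvature of $D$ vanishes for almost all $p$, then $(C,x_1,\dots,x_n)$ and the normal form of $D$ are defined over $\Qb$.

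{\bf Proof.} By the second part of Theorem 3 it suffices to treat the pointed curve. If it is not defined over $\Qb$, we construct a non-isotrivial family $Y\to B$ as in the proof of that theorem. Put $\beta_i=1-\theta_i=\langle\theta_i\rangle$, and $\beta_I=\sum_{i\in I}\beta_i$ for a set $I$ of sections. On $Y$ we have
$$\Big(\omega+\sum\beta_ix_i\Big)^2=\omega^2+\sum(1-\theta_i^2)\psi_i.$$

Contract, one at a time, the $(-1)$-curves in fibers which meet a set $I$ of sections with $\beta_I\le1$. Each contraction increases $(\omega+\sum\beta_ix_i)^2$ by $(1-\beta_I)^2$. At the end this class has positive degree on all fiber components except unmarked $(-2)$-curves. Contracting those does not change its square and gives a family of weighted stable curves. So by (\ref{cm})
\begin{equation}\label{pos}
\omega^2+\sum(1-\theta_i^2)\psi_i+\sum_I(1-\beta_I)^2>0,
\end{equation}
where the last sum runs over the contracted $(-1)$-curves.

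Each of these curves corresponds to its own node $e$ of $Y$. This node cuts off a tree of rational curves carrying the sections from $I$. Let $\Gamma$ be the component of the tree through $e$. By Lemma 2 the operator $D_\Gamma$ has zero $p$-curvature for almost all $p$. It is nonsingular outside the nodes and the sections, and its differences of exponents there are the corresponding $|\nu_{e'}|$ and $\theta_i$. Lemma 5 and induction on the tree give $\langle\nu_e\rangle\le\beta_I$. Hence $|\nu_e|\ge1-\beta_I\ge0$.

At all other nodes $\nu_e^2\ge0$ by Theorem 2. So (\ref{pos}) contradicts (\ref{fuchs}). $\square$

Thus the Grothendieck--Katz conjecture holds for every operator with such exponents which is not defined over $\Qb$ in the above sense.

\section{Examples}

{\bf Example 1.} Let $D=\frac{d}{dx}P\frac{d}{dx}+Q$ be as in the Claim. Its exponents are $0,0$ at the roots of $P$ and $\frac{m-1}{2},\frac{m-1}{2}$ at $\infty$. So $n=m+1\ge4$ and all $\theta_i=0$. By Theorem 3, after an affine change of $x$ the roots of $P$ are algebraic, and so are the coefficients of
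$$u=\frac{Q}{P}-\frac{P''}{2P}+\frac{P'^2}{4P^2}.$$
This proves the Claim.

Suppose now that $P(0)=0$, and that $Dy=0$ has a solution $y=1+y_1x+y_2x^2+\dots$ whose coefficients lie in a finitely generated ring. For large $p$ this solution gives a zero eigenvalue of the $p$-curvature. The trace is zero as well, because the Wronskian $1/P$ is rational. So $D$ is globally nilpotent. For $m=3$ the $y_k$ satisfy the Ap\'ery-like recurrences studied by Zagier \cite{Z}. We see that for every $m$, as long as $P$ has simple roots, such recurrences with integral solutions have no continuous parameters other than the rescaling of $x$.

{\bf Example 2.} Let $\beta_i$ be rational numbers with $\sum\beta_i=2$. The operator
$$D=\Big(\frac{d}{dx}+\sum_{i=1}^n\frac{\beta_i}{x-x_i}\Big)\frac{d}{dx}$$
annihilates the Schwarz--Christoffel integral $\int\prod(x-x_i)^{-\beta_i}dx$. It is nonsingular at $\infty$, and $\theta_i=|1-\beta_i|$. Both factors have zero $p$-curvature for almost all $p$, so $D$ is globally nilpotent for \emph{arbitrary} points $x_i$. Hence Theorem 3 needs a bound on the exponents. The case $n=4$, $\beta_i=\frac12$ shows that the strict inequality in the definition of smallness cannot be dropped.

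{\bf Example 3.} Pull back the Legendre operator along the map $x\mapsto(x^2-1)/(t^2-1)$. The result is globally nilpotent over $\Q(t)$. It has $\theta=0$ at $x=\pm1,\pm t,\infty$, and an apparent singularity with $\theta=2$ at $x=0$. So a single apparent singularity can destroy rigidity. Here $Y$ is $\P^1\times\P^1$ blown up at six points. We have $\psi=1$ for the sections $0,\infty$, and $\psi=2$ for the other four. The left hand side of (\ref{ineq}) equals $-6-3+1+8=0$, so the inequality is sharp.

{\bf Remark 2.} In Example 3 the monodromy does not depend on $t$, and in Example 2 its semisimplification does not depend on the $x_i$. One expects the semisimplified monodromy to be constant in every globally nilpotent family. For arbitrary exponents our method gives only (\ref{ineq}), and this question remains open.

\end{document}
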